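# Inference on a Single Coefficient of the Binary Choice Model in Growing Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the dimension $p$ is fixed and Manski's binary choice model has smoothness $h>1$, Horowitz's smoothed maximum score estimator is asymptotically normal at the rate $n^{-h/(2h+1)}$. We determine what remains of this when $p$ grows. A multilevel correction of the smoothed score equation, computable in polynomial time, retains the fixed-dimensional Gaussian limit for every linear contrast whenever $p=o(n^{1-1/h})$. No estimator retains the rate when $p/n^{1-1/h}\to\infty$. For all $p$ up to $n$ divided by a power of $\log n$, the minimax error for one coefficient is, up to constants,
$$n^{-h/(2h+1)}+\frac{(p/n)^{h^2/(2h+1)}}{\log^{h/2}(e+p/n^{1-1/h})}.$$
Without smoothness, one coefficient is as hard to estimate as the whole vector, up to logarithms.

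## 1. Introduction

We observe $n$ independent copies of $(V,Z,Y)$, where $V\in\mathbb R$, $Z\in\mathbb R^p$ and
$$Y=\operatorname{sgn}(V+Z^\top\beta+\epsilon),\qquad \operatorname{med}(\epsilon\mid V,Z)=0.\tag{1.1}$$
This is the binary choice model of Manski (1975, 1985), with the scale fixed by giving $V$ the coefficient one. Manski estimated $\beta$ by maximizing the empirical version of the score $S(b)=\mathbb E[Y\operatorname{sgn}(V+Z^\top b)]$. For fixed $p$, Kim and Pollard (1990) found the rate $n^{-1/3}$ and a non-Gaussian limit. Horowitz (1992) smoothed the score and obtained a Gaussian limit at the rate $n^{-h/(2h+1)}$, where $h$ measures smoothness along the index. Horowitz (1993) showed that this rate is optimal.

Mukherjee, Banerjee and Ritov (2021), hereafter MBR, began the study of growing dimensions. Under a transition condition and a wedge condition, they found that the minimax $\ell_2$ rate is $(p/n)^{1/3}$, or $(s\log p/n)^{1/3}$ for $s$-sparse parameters, up to logarithms. Feng, Ning and Zhao (2022) obtained the sparse $\ell_2$ rate under smoothness.

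MBR ended by asking whether a smoothed score estimator allows inference on components of $\beta$ when $p$ grows. Two later papers give sufficient conditions. Chen et al. (2024) prove asymptotic normality of Newton iterates for the smoothed score with diverging $p$. Feng, Duan, Ning and Zhao (2024) give a decorrelated score test for sparse models. To our knowledge, neither the largest dimension that allows inference at Horowitz's rate nor the best accuracy for one coefficient was known. We determine both.

**Connections to functional estimation:** The coefficient $\beta_1$ is a nonlinear functional of a high-dimensional object. In regular models, such functionals are debiased by iterated bootstrap or by Taylor expansions on split samples; see Koltchinskii and Zhilova (2021), Koltchinskii (2022), and Chang and Kuchibhotla (2026). The exponent $1-1/h$ is familiar from that work as a threshold for root-$n$ estimation. Those results do not apply here, because the derivatives of $S$ have no root-$n$ estimators, and each further derivative is harder to estimate.

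We split every derivative across bandwidths and discard the products in which too many factors use fine bandwidths. This truncation follows the idea of Robins et al. (2008). Our recursion with independent copies resembles the multilevel Picard scheme of E et al. (2019). A logarithmic gain from polynomials of growing degree, matched by a lower bound with two mixtures, goes back to Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011).

**Major findings:** Section 2 contains three theorems.

- Theorem 2.4 gives asymptotic normality and confidence intervals for $p=o(n^{1-1/h})$. It requires no sparsity, no knowledge of the design, and no smoothness in $Z$.
- Theorem 2.5 gives the exact minimax rate for one coefficient, and shows that $n^{1-1/h}$ is the critical dimension.
- Theorem 2.7 shows that under the assumptions of MBR alone, debiasing can gain at most logarithmic factors, whether $p\le n$ or $p\gg n$.

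Section 3 treats computation, Section 4 records what remains open, and Section 5 contains the proofs.

## 2. Asymptotic properties and minimax bounds

Let $R=V+Z^\top\beta$, let $f(\cdot\mid z)$ be its conditional density given $Z=z$, and put
$$g(t,z)=\mathbb E[Y\mid R=t,Z=z]\,f(t\mid z).$$
The median restriction gives $t\,g(t,z)\ge0$. Fix $h\ge1$ and $M\ge1$, and set $\ell=\lceil h\rceil-1$. The Hölder norm of a function on $\mathbb R$ is the largest supremum norm of its derivatives of orders $0,\dots,\ell$, plus the $(h-\ell)$-Hölder constant of its $\ell$th derivative. We write $\|\cdot\|$ for Euclidean and operator norms.

**Assumption 2.1 (Covariates).** We have $\|\beta\|\le1$, $f\le M$, and $\mathbb E\exp\{(u^\top Z)^2/M^2\}\le2$ for all unit vectors $u$. Also, $\mathbb E[f(t\mid Z)ZZ^\top]\succeq I/M$ for $|t|\le1/M$.

**Assumption 2.2 (Smoothness).** The Hölder norm of $g(\cdot,z)$ is at most $L(z)$, where $\mathbb EL(Z)^4\le M^4$.

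**Assumption 2.3 (Curvature).** $\mathbb E[g(u^\top Z,Z)\,u^\top Z]\ge\|u\|^2/M$ whenever $\|u\|\le2$.

Let $\mathcal P$ be the class of laws satisfying (1.1) and these assumptions.

**Discussion of the assumptions:** Continuity gives $g(0,z)=0$. The gradient of $S/2$ is
$$\Psi(b)=\mathbb E[g(Z^\top(\beta-b),Z)Z],$$
so $\Psi(\beta)=0$. Assumption 2.3 is a differential form of the bound $S(\beta)-S(b)\gtrsim\|b-\beta\|^2$ used by MBR. For $h>1$, letting $u\to0$ gives
$$Q:=\mathbb E[\partial_tg(0,Z)ZZ^\top]\succeq I/M.$$

The vector $Z$ may contain an intercept and discrete variables. For example, let $Z$ be sub-Gaussian with $\mathbb EZZ^\top\succeq cI$. Let $V$ and $\epsilon_0$ be standard normal, with $V,\epsilon_0,Z$ independent. Then $\epsilon=\varsigma(Z)\epsilon_0$ is allowed for any measurable $\varsigma$ bounded away from zero and infinity.

For $p\le n$ we use four scales:
$$\delta_0=(p/n)^{1/(2h+1)},\qquad r=\delta_0^h,\qquad \eta=\delta_0^{h-1},\qquad \delta_*=n^{-1/(2h+1)}.$$
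Here $r$ and $\eta$ will be the errors of pilot estimators of $\beta$ and $Q$, and $\delta_*$ is Horowitz's bandwidth. Note that
$$r/\delta_*=(p/n^{1-1/h})^{h/(2h+1)}.$$

### 2.1. The estimator

Let $h>1$. Fix a real, even Schwartz function $K$ whose Fourier transform equals one near zero and vanishes outside $[-1,1]$. Put $K_\delta(x)=K(x/\delta)/\delta$. A batch of $m$ observations gives the smoothed score equation
$$\hat\Psi_\delta(b)=\frac1m\sum_iY_iK_\delta(V_i+Z_i^\top b)Z_i,\qquad \Psi_\delta(b)=\mathbb E\hat\Psi_\delta(b).$$

**Pilots.** On a first batch, start from $b_1=0$ and run
$$b_{i+1}=\Pi\Big\{b_i+\frac{2M}{i+1}Y_iK_{\delta_0}(V_i+Z_i^\top b_i)Z_i\Big\},\tag{2.1}$$
where $\Pi$ projects onto the unit ball. Call the last iterate $b$. Stochastic gradient steps on a smoothed score were used for Massart noise by Diakonikolas et al. (2020). On a second batch, compute the symmetric matrix $-\nabla\hat\Psi_{\delta_0}(b)$ and raise any eigenvalue below $1/M$ to $1/M$. Call the result $\hat Q$.

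**Corrections.** Put $\delta_\kappa=2^{-\kappa}\delta_0$ for $\kappa\ge0$. On a fresh batch, define the vector-valued $j$-linear maps
$$\hat T_{j,\kappa}=\frac1{j!}\nabla^j\big(\hat\Psi_{\delta_\kappa}-\hat\Psi_{\delta_{\kappa-1}}\big)(b),\qquad \hat\Psi_{\delta_{-1}}:=0,$$
with one exception: add $\hat Q$ to $\hat T_{1,0}$.

An *array* is a finite sequence $w=(w_\lambda)_{\lambda\ge0}$ of random vectors, extended by zeros. A *step with parameters $(\Lambda,q,N)$* takes $q$ independent copies $w^1,\dots,w^q$ of an array and a fresh batch. It returns the array
$$w'_\lambda=\hat Q^{-1}\sum_{j=0}^q\ \sum_{\substack{\kappa+\lambda_1+\dots+\lambda_j=\lambda\\ \kappa\le\Lambda}}\hat T_{j,\kappa}[w^1_{\lambda_1},\dots,w^j_{\lambda_j}],\qquad 0\le\lambda\le N.\tag{2.2}$$
Without the cutoff $N$, the sum of the $w'_\lambda$ would be unbiased for the degree-$q$ Taylor polynomial of the Newton map $u\mapsto u+\hat Q^{-1}\Psi_{\delta_\Lambda}(b+u)$ at $u=\sum_\lambda\mathbb Ew_\lambda$. The cutoff removes the noisiest products.

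Choose a bandwidth $\delta=\delta_\Lambda\in[r,\delta_0]$. Starting from the zero array, apply $\ell+1$ steps with parameters $(\Lambda,\ell,\Lambda)$, and form $b+\sum_\lambda w_\lambda$. Including the pilots, this uses $B=2+\sum_{k=0}^\ell\ell^k$ batches, which we take of equal size. For simplicity assume that $B$ divides $n$. Rotate the roles of the batches cyclically, and let $\hat\beta$ be the average of the $B$ results.

For a unit vector $a$, put
$$\hat v^2=\frac1n\sum_{i=1}^n\{K_\delta(V_i+Z_i^\top b)\,a^\top\hat Q^{-1}Z_i\}^2.$$
The $i$th term uses the pilots of the rotation in which observation $i$ belongs to the last step.

### 2.2. Asymptotic distribution

**Theorem 2.4.** Let $h>1$, $p\le n$, $\delta=\delta_\Lambda\in[r,\delta_0]$ and $\omega=Q^{-1}a$. Uniformly over $\mathcal P$ and unit vectors $a$,
$$a^\top(\hat\beta-\beta)=\frac1n\sum_{i=1}^nY_iK_\delta(R_i)\,\omega^\top Z_i+O_P\Big(\frac r\delta\big\{\delta^h+(n\delta)^{-1/2}\big\}\Big).\tag{2.3}$$
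If $r=o(\delta)$ and $\delta=O(\delta_*)$, then, with the same uniformity,
$$\frac{\sqrt n\,\{a^\top(\hat\beta-\beta)-\omega^\top\Psi_\delta(\beta)\}}{\hat v}\ \Rightarrow\ N(0,1).$$
Here $\hat v^2\asymp1/\delta$ in probability and $|\omega^\top\Psi_\delta(\beta)|\le C\delta^h$.

The leading term in (2.3) is the influence expansion of Horowitz's estimator in fixed dimension. Suppose $p=o(n^{1-1/h})$. Then $\delta\asymp\delta_*$ gives his rate and limit. Any choice $r\ll\delta\ll\delta_*$ makes
$$a^\top\hat\beta\pm z_{\alpha/2}\,\hat v/\sqrt n$$
a confidence interval of asymptotic level $1-\alpha$, uniformly over $\mathcal P$.

**Remark.** Orders of magnitude explain why several bandwidths are used. One Newton correction leaves a remainder of order $r\eta$, which is negligible only for $p\ll n^{(h-1)/(2h-1)}$. An empirical Hessian at bandwidth $\delta_*$ has error of order $(p/(n\delta_*^3))^{1/2}$, which is small only for $p\ll n^{(2h-2)/(2h+1)}$. For $h=2$ these limits are $n^{1/3}$ and $n^{2/5}$, whereas Theorem 2.4 reaches $n^{1/2}$.

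### 2.3. The minimax rate

Let $\mathfrak R(n,p)$ be the infimum of those $t$ for which some estimator $\hat\theta$ satisfies $\sup_{P\in\mathcal P}P(|\hat\theta-\beta_1|>t)\le1/4$.

**Theorem 2.5.** Let $h>1$, $M\ge M_0(h)$, $n\ge3$ and $\Gamma=h^2(2h+1)/(h-1)$.

(a) If $p\le n/(\log n)^\Gamma$, then
$$\mathfrak R(n,p)\asymp n^{-h/(2h+1)}+\frac{(p/n)^{h^2/(2h+1)}}{\log^{h/2}(e+p/n^{1-1/h})}.$$

(b) For all $p\le n$,
$$\delta_*^h+r^h/(\log n)^h\lesssim\mathfrak R(n,p)\lesssim\delta_*^h+r^h.$$

The constants depend only on $h$ and $M$. The upper bounds are attained in polynomial time and hold for every contrast $a^\top\beta$ with $\|a\|=1$. They also hold for any fixed error probability, with constants depending on it.

Dividing these bounds by $\delta_*^h$ identifies the critical dimension.

**Corollary 2.6.** For $p\le n$, the rate $n^{-h/(2h+1)}$ is attainable for one coefficient if and only if $p=O(n^{1-1/h})$.

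**Remark.** For $h=2$ the rate is $n^{-2/5}+(p/n)^{4/5}/\log(e+p/\sqrt n)$. In general the transition occurs when $r$, the uncertainty in the fitted index, reaches Horowitz's bandwidth. Beyond this point, features of $g$ slightly finer than $r$ can still be recovered by polynomials of logarithmic degree. This produces the logarithm.

### 2.4. The model without smoothness

Write $X=(V,Z)$ and normalize the coefficient vector $\beta^0\in\mathbb R^{p+1}$ to unit length. The transition and wedge conditions of MBR, with a fixed transition constant, are
$$P\{|P(Y=1\mid X)-\tfrac12|\le t\}\le C_1t\qquad(0\le t\le t^*),$$
$$P\{\operatorname{sgn}(X^\top b^0)\ne\operatorname{sgn}(X^\top\beta^0)\}\ge c_1\|b^0-\beta^0\|\qquad(\|b^0\|=1).$$

**Theorem 2.7.** There are absolute constants $C_1,c_1,t^*$ for which the minimax error for one coordinate of $\beta^0$, under these two conditions, is at least

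(a) $c\,(p/n)^{1/3}/\log n$, if $p\le n$ and $n\ge3$;

(b) $c_\gamma(s\log p/n)^{1/3}$ over $s$-sparse parameters, if $3\le s\le p^{1/2-\gamma}$ for a fixed $\gamma>0$ and $s\log p\le n$.

Up to logarithms, these are MBR's upper bounds for the whole vector.

## 3. Computational aspects

No tensor is stored. For each observation, the inner sum in (2.2) is a coefficient of a product of polynomials in one variable, with coefficients $Z_i^\top w^k_\lambda$. All the parameters $\Lambda,q,N$ used in this paper are $O(\log n)$. Counting an evaluation of a derivative of $K$ as one operation, the corrections cost $np$ times a power of $\log n$. Forming and inverting $\hat Q$ costs $O(np^2)$. No nonconvex problem is solved.

## 4. Concluding discussion

**Multinomial choice.** The proofs of (2.3) and of the upper bounds use only $|Y|\le1$, the equation $g(0,z)=0$, and Assumptions 2.1–2.3. They therefore cover pairwise comparisons in the multinomial model (Fox, 2007). Take $Y$ to be the difference of two choice indicators and $(V,Z)$ the difference of the corresponding covariates. The rank ordering property supplies the sign restriction.

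**What remains open.** The estimators use $h$ and $M$, and we do not treat adaptation. Logarithmic gaps remain in Theorem 2.5(b) and Theorem 2.7. For $p\gg n$ we prove only the negative result in Theorem 2.7(b). We have not studied finite-sample performance.

## 5. Proofs

Constants $C,c$ may change from line to line. They depend only on $h$, $M$, $K$ and the confidence level. In particular, they do not depend on the order $j$ of a derivative. In Sections 5.1–5.4, $h>1$.

### 5.1. Preliminary bounds

Let $g_\delta(t,z)=\int g(t+\delta x,z)K(x)\,dx$ for $0<\delta\le1$. With derivatives taken in $t$ and $L=L(z)$,
$$\begin{aligned}|g_\delta^{(j)}-g^{(j)}|&\le CL\delta^{h-j}&&(j\le\ell),\\ |g_\delta^{(j)}|&\le CL\delta^{h-j}&&(j>\ell),\\ |g_\delta^{(j)}|&\le CL\delta^{1-j}&&(j\ge1).\end{aligned}\tag{5.1}$$
The first bound follows from Taylor's theorem, since $\int K=1$ and the higher moments of $K$ vanish. For $j=\ell+1$, the second follows from $\int K'=0$ and the Hölder continuity of $g^{(\ell)}$. The third is immediate for $j=1$. The last two extend to larger $j$ by Bernstein's inequality: if a bounded function $\varphi$ has spectrum in $[-1/\delta,1/\delta]$, then $\|\varphi'\|_\infty\le\|\varphi\|_\infty/\delta$.

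Plancherel's theorem gives $\|K^{(j)}\|_2\le\|K\|_2$. Hence, for any fixed $b$,
$$\begin{aligned}\mathbb E[YK_\delta^{(j)}(V+Z^\top b)\mid Z]&=(-1)^jg_\delta^{(j)}(Z^\top(\beta-b),Z),\\ \mathbb E[K_\delta^{(j)}(V+Z^\top b)^2\mid Z]&\le C\delta^{-2j-1}.\end{aligned}\tag{5.2}$$

Sub-Gaussianity gives $\|u^\top Z\|_{L^k}\le C\sqrt k$ for unit $u$. A net argument then gives $(\mathbb E\|Z\|^k)^{1/k}\le C(\sqrt p+\sqrt k)$. By Hölder's inequality, unit vectors $u_0,\dots,u_j$ satisfy
$$\mathbb E\Big[L(Z)\prod_{k=0}^j|u_k^\top Z|\Big]\le C^{j+1}\sqrt{j!}.\tag{5.3}$$
It follows that $\|Q\|\le C$ and
$$\begin{gathered}\|\Psi_\delta(b)-\Psi(b)\|\le C\delta^h,\qquad \|\Psi(b)\|\le C\|b-\beta\|,\\ \|\nabla\Psi_\delta(b)+Q\|\le C\big(\delta^{h-1}+\|b-\beta\|^{(h-1)\wedge1}\big).\end{gathered}\tag{5.4}$$
The last bound is at most $C\eta$ when $\delta\le\delta_0$ and $\|b-\beta\|\le Cr$.

Finally, $\|K_\delta(\cdot+t)-K_\delta\|_2^2\le Ct^2\delta^{-3}$. Thus, for unit $u$,
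$$\mathbb E\big[(u^\top Z)^2\{K_\delta(V+Z^\top b)-K_\delta(R)\}^2\big]\le C\|b-\beta\|^2\delta^{-3}.\tag{5.5}$$

**Lemma 5.1.** Suppose the pilot batches have size at least $cn$. For each $\alpha>0$ there is a $C$ such that, with probability at least $1-\alpha$,
$$\|b-\beta\|\le Cr,\qquad\|\hat Q-Q\|\le C\eta.\tag{5.6}$$

*Proof.* By Assumption 2.3 and (5.4), every $b'$ in the unit ball satisfies
$$\langle\Psi_{\delta_0}(b'),b'-\beta\rangle\le-\|b'-\beta\|^2/(2M)+Cr^2.$$
The stochastic gradient in (2.1) has second moment at most $Cp/\delta_0=Cnr^2$. Therefore $e_i=\mathbb E\|b_i-\beta\|^2$ satisfies, for $i\le n$,
$$e_{i+1}\le\frac{i-1}{i+1}\,e_i+\frac{Cnr^2}{(i+1)^2}.$$
Multiplying by $i(i+1)$ and summing gives $\mathbb E\|b-\beta\|^2\le Cr^2$.

Now condition on $b$. For unit $u$, the variable $YK'_{\delta_0}(V+Z^\top b)(u^\top Z)^2$ has $k$th absolute moment at most $k!\,C^k\delta_0^{1-2k}$. Bernstein's moment inequality over a $1/4$-net of size $9^p$ gives
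$$\mathbb E\|\nabla\hat\Psi_{\delta_0}(b)-\nabla\Psi_{\delta_0}(b)\|\le C\Big(\sqrt{\frac p{n\delta_0^3}}+\frac p{n\delta_0^2}\Big)\le C\eta.$$
Apply (5.4) and Markov's inequality. Since $Q\succeq I/M$, raising the eigenvalues at most doubles the error. ∎

### 5.2. Analysis of one step

Condition on pilots satisfying (5.6), and put $\Delta=\beta-b$. Recall that $\|\hat Q^{-1}\|\le M$. For a random vector $w$, define the seminorm
$$\operatorname{sd}(w)=\sup_{\|u\|=1}\operatorname{Var}(u^\top w)^{1/2}.$$
Fix $1\le J\le p$, and suppose all correction batches have size at least $cn/J$. Call an array *regular* if, for every $\lambda$,
$$\|\mathbb Ew_\lambda\|\le Cr2^{-\lambda h},\qquad \operatorname{sd}(w_\lambda)\le Cr2^{\lambda/2}\sqrt{J/p}.\tag{5.7}$$
Write $\bar w=\sum_\lambda\mathbb Ew_\lambda$. A regular array has $\|\bar w\|\le Cr$.

**Proposition 5.2.** Apply a step $(\Lambda,q,N)$, with $q\ge\ell$ and $N\ge\Lambda$, to a regular array. Put $\delta=\delta_\Lambda$, $\rho=r/\delta$, $\bar\rho=1\vee\rho$, and
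$$G_1=\rho\sum_{j=1}^q\frac{C^j\bar\rho^{\,j-1}}{\sqrt{j!}},\qquad G_2=\rho\sum_{j=1}^q\frac{C^j\bar\rho^{\,j-1}(J+j)^{j/2}}{j!}.$$

(a) The mean of the output satisfies
$$\|\bar w'-\Delta-\hat Q^{-1}\Psi_\delta(\beta)\|\le C\eta\|\bar w-\Delta\|+C\delta^h\Big\{\frac{(C\rho)^{q+1}}{\sqrt{(q+1)!}}+G_12^{-(N-\Lambda)/2}\Big\}.$$

(b) Its fluctuation satisfies
$$\operatorname{sd}\Big(\sum_\lambda w'_\lambda-\hat Q^{-1}\hat\Psi_\delta(b)\Big)\le CG_2\,2^{N-\Lambda}\sqrt{J/(n\delta)}.$$

(c) If $q=\ell$, $N=\Lambda$ and $\rho J^{\ell/2}\le1$, the output is regular, with larger constants.

The constants in (a), in $G_1$, and in the first bound of (5.7) do not depend on the sizes of the correction batches.

*Proof.* We use throughout the identities $r^2=p/(n\delta_0)$ and $r2^{-\kappa h}=\delta_\kappa^h$. By (5.2) and (5.4), the terms with $j=0$, namely $(\hat T_{0,\kappa})_{\kappa\le\Lambda}$, form a regular array. They sum to $\hat\Psi_\delta(b)$.

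*Step 1: means of the other terms.* Put $\rho_\kappa=r/\delta_\kappa=2^{\kappa-\Lambda}\rho$, so that $\rho_0=\eta$. Let $\varphi_0=g_{\delta_0}$ and $\varphi_\kappa=g_{\delta_\kappa}-g_{\delta_{\kappa-1}}$ for $\kappa\ge1$. For $j\ge1$, $\kappa\le\Lambda$ and $(j,\kappa)\ne(1,0)$, the bounds (5.1) give
$$r^j|\varphi_\kappa^{(j)}|\le CL\,r2^{-\kappa h}\rho_\kappa\bar\rho^{\,j-1}.\tag{5.8}$$
For $\kappa\ge1$ this uses $r^j\delta_\kappa^{h-j}=r2^{-\kappa h}\rho_\kappa^j$. For $\kappa=0$ and $j\ge2$ it uses $r^j\delta_0^{1-j}=r\eta^{j-1}\le r\rho_0$. In the exceptional case, (5.4) and (5.6) give $\|\mathbb E\hat T_{1,0}\|\le C\rho_0$.

Consider a term $F=\hat T_{j,\kappa}[x_1,\dots,x_j]$ of (2.2), where $j\ge1$ and $x_k=w^k_{\lambda_k}$. Let $\lambda=\kappa+\sum_k\lambda_k$ be its total level. Independence, (5.3) and (5.8) give
$$\|\mathbb EF\|\le r2^{-\lambda h}\,\rho_\kappa\,\frac{C^j\bar\rho^{\,j-1}}{\sqrt{j!}}.\tag{5.9}$$

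*Step 2: variances.* We claim that
$$\operatorname{sd}(F)\le r2^{\lambda/2}\sqrt{J/p}\;\rho_\kappa\,\frac{C^j\bar\rho^{\,j-1}(J+j)^{j/2}}{j!}.\tag{5.10}$$
By (5.7), there are unit vectors $e_k$ such that, for fixed $z$,
$$\mathbb E(x_k^\top z)^2\le Cr^22^{\lambda_k}H_k(z),\qquad H_k(z)=(e_k^\top z)^2+J\|z\|^2/p.$$
Since $J\le p$, we have $\|H_k(Z)\|_{L^{4j}}\le C(J+j)$. Hölder's inequality then gives, for unit $u$ and $\mathcal S\subseteq\{1,\dots,j\}$,
$$\mathbb E\Big[(1+L(Z)^2)(u^\top Z)^2\prod_{k\in\mathcal S}(x_k^\top Z)^2\Big]\le C\prod_{k\in\mathcal S}Cr^22^{\lambda_k}(J+j),\tag{5.11}$$
where $Z$ is independent of the $x_k$.

Split $\operatorname{Var}(u^\top F)$ by conditioning on $x_1,\dots,x_j$. By (5.2) and (5.11), the expected conditional variance is at most
$$\frac{CJ}{(j!)^2\,n\delta_\kappa^{2j+1}}\prod_{k=1}^jCr^22^{\lambda_k}(J+j).$$
Since $1/(n\delta_\kappa)=r^22^\kappa/p$ and $\rho_\kappa^j\le\rho_\kappa\bar\rho^{\,j-1}$, this is within the square of (5.10).

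For $(j,\kappa)\neq(1,0)$, the conditional mean is linear in each $x_k$. Up to sign, its coefficient vector is
$$c_k=\frac1{j!}\,\mathbb E_Z\Big[\varphi_\kappa^{(j)}(Z^\top\Delta,Z)\,(u^\top Z)\prod_{k'\ne k}(x_{k'}^\top Z)\;Z\Big].$$
The Efron–Stein inequality bounds the variance of the conditional mean by $\sum_k\operatorname{sd}(x_k)^2\,\mathbb E\|c_k\|^2$. For any scalar function $\psi$ we have $\|\mathbb E[\psi(Z)Z]\|^2\le C\,\mathbb E\psi(Z)^2$. Applying (5.7), (5.8) and (5.11) bounds this sum by the square of (5.10) as well. For $(j,\kappa)=(1,0)$, use $\|\mathbb E\hat T_{1,0}\|\le C\rho_0$ directly.

*Step 3: summation.* Let $U_\lambda$ be the sum of all terms $F$ with $1\le j\le q$ and total level $\lambda$, defined also for $\lambda>N$. At most $4^j2^{k/2}$ nonnegative integer $j$-tuples have sum $k$. Moreover,
$$\sum_{\kappa\le\Lambda}\rho_\kappa2^{(\lambda-\kappa)/2}\le4\rho\,2^{(\lambda-\Lambda)/2}.$$
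Hence (5.9) and (5.10) give
$$\begin{aligned}\|\mathbb EU_\lambda\|&\le G_1\,2^{(\lambda-\Lambda)/2}\,r2^{-\lambda h},\\ \operatorname{sd}(U_\lambda)&\le G_2\,2^{(\lambda-\Lambda)/2}\,r2^{\lambda/2}\sqrt{J/p}.\end{aligned}\tag{5.12}$$
Under the hypotheses of (c), $G_1$ and $G_2$ are bounded, which proves (c). Summing the second bound over $\lambda\le N$ proves (b).

For (a), independence and multilinearity give
$$\bar w'=\bar w+\hat Q^{-1}\sum_{j=0}^q\frac{\nabla^j\Psi_\delta(b)[\bar w,\dots,\bar w]}{j!}-\hat Q^{-1}\sum_{\lambda>N}\mathbb EU_\lambda.$$
By (5.12), the last sum has norm at most $CG_1\delta^h2^{-(N-\Lambda)/2}$. By (5.1) and (5.3), the Taylor polynomial differs from $\Psi_\delta(b+\bar w)$ by at most $\delta^h(C\rho)^{q+1}/\sqrt{(q+1)!}$.

Finally, by (5.4) and (5.6), the map $u\mapsto u+\hat Q^{-1}\Psi_\delta(b+u)$ is $C\eta$-Lipschitz on the ball of radius $Cr$. Its value at $\Delta$ is $\Delta+\hat Q^{-1}\Psi_\delta(\beta)$. This proves (a). ∎

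### 5.3. Proof of Theorem 2.4

Take $J=1$ and consider one rotation. Here $\eta\le\rho\le1$, and $G_1,G_2\le C\rho$. By Proposition 5.2(c), all $\ell+1$ arrays are regular.

Let $\bar w^{(t)}$ be the mean after $t$ steps. Since $\|\Psi_\delta(\beta)\|\le C\delta^h$, part (a) gives by induction
$$\|\bar w^{(t)}-\Delta\|\le C(r\eta^t+\delta^h),\qquad t\le\ell+1.\tag{5.13}$$
Now $r\eta^{\ell+1}\le r\eta^h=r^h\le\rho\delta^h$. Applying (a) to the last step therefore gives
$$\bar w^{(\ell+1)}-\Delta=\hat Q^{-1}\Psi_\delta(\beta)+O(\rho\delta^h).$$
Together with (b), this shows that the error of the contrast in this rotation is
$$a^\top\hat Q^{-1}\big\{\Psi_\delta(\beta)+\hat\Psi_\delta(b)-\Psi_\delta(b)\big\}+O_P\big(\rho\{\delta^h+(n\delta)^{-1/2}\}\big),$$
where $\hat\Psi_\delta$ uses the last batch.

By (5.5), replacing $b$ by $\beta$ in the centered sum costs $O_P(\rho(n\delta)^{-1/2})$. Since $\|\hat Q^{-1}a-\omega\|\le C\eta\le C\rho$, replacing $\hat Q^{-1}a$ by $\omega$ stays within the same remainder. The last batches of the $B$ rotations partition the sample. Averaging therefore proves (2.3).

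Let $\zeta_i=Y_iK_\delta(R_i)\omega^\top Z_i$. Assumption 2.1 and $\|\omega\|\asymp1$ give
$$\mathbb E\zeta_i^2\asymp\delta^{-1},\qquad \mathbb E\zeta_i^4\le C\delta^{-3},$$
and (5.4) gives $|\mathbb E\zeta_i|\le C\delta^h$. Also $n\delta\ge nr\to\infty$. Lyapunov's theorem applies, and Chebyshev's inequality gives $n^{-1}\sum_i\zeta_i^2/\operatorname{Var}(\zeta_1)\to1$ in probability.

By the triangle inequality in the empirical $L^2$ norm, together with (5.5) and (5.6),
$$\Big|\hat v-\Big(n^{-1}\sum_i\zeta_i^2\Big)^{1/2}\Big|=O_P(\rho\,\delta^{-1/2}).$$
When $\rho\to0$ and $\delta=O(\delta_*)$, the remainder in (2.3) is $o_P((n\delta)^{-1/2})$. The normal limit follows. ∎

### 5.4. Upper bounds in Theorem 2.5

Choose the smallest $\delta_\Lambda\ge r\vee\delta_*$. Then (2.3) gives an error of order $\delta_*^h+r^h$, which is the upper bound in (b). It also proves the upper bound in (a) when $x:=r/\delta_*$ is below any fixed constant.

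Suppose now that $x$ is large. Put $J=\lfloor c_2\log x\rfloor\ge1$, where the small constant $c_2$ is chosen last. Then $J\le p$ and $J\le\log n$. The hypothesis of (a) says $\eta\le(\log n)^{-h^2}$, so
$$\eta\,J^{(\ell+1)h/2}\le1.\tag{5.14}$$

Use half of the sample for the pilots. Choose $\delta_{\Lambda'}\in[J^{\ell/2}r,\,2J^{\ell/2}r)$, which is possible by (5.14). Starting from zero, apply $\ell+1$ steps with parameters $(\Lambda',\ell,\Lambda')$. By Proposition 5.2(c) and the induction giving (5.13), the resulting array is regular and satisfies
$$\|\bar w-\Delta\|\le CJ^{\ell h/2}r^h.$$

Next choose $\delta=\delta_\Lambda\in[r/\sqrt J,\,2r/\sqrt J)$. Apply one final step with
$$q=AJ,\qquad N=\Lambda+AJ,$$
where $A\ge\ell$ is a large fixed integer. The whole construction needs $O(AJ)$ correction batches, so each can have size at least $c_An/J$. The estimator is $a^\top(b+\sum_\lambda w'_\lambda)$.

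*Bias.* Since $\bar\rho\le\sqrt J$,
$$G_1\le\sum_{j\ge1}\frac{(C\sqrt J)^j}{\sqrt{j!}}\le e^{CJ},\qquad \frac{(C\rho)^{q+1}}{\sqrt{(q+1)!}}\le\Big(\frac C{\sqrt A}\Big)^{q+1}.$$
These constants do not depend on $A$. Fix $A$ so large that the expression in braces in Proposition 5.2(a) is at most two. By (5.14), the bias is then at most
$$C\delta^h+C\eta J^{\ell h/2}r^h\le C(r/\sqrt J)^h.$$

*Variance.* We have $G_2\le\sum_{j\ge1}(C_AJ)^j/j!\le e^{C_AJ}$. By Proposition 5.2(b) and (5.2), the standard deviation is at most
$$e^{C'_AJ}(nr)^{-1/2}=e^{C'_AJ}\,r^hx^{-h-1/2}.$$
Choose $c_2\le1/(2C'_A)$. The bound is then at most $r^hx^{-h}=\delta_*^h$.

Since $J\asymp\log(e+p/n^{1-1/h})$, Chebyshev's inequality and Lemma 5.1 complete the proof. ∎

### 5.5. Lower bounds in Theorem 2.5

We now allow $h=1$. Put $\sigma_*=r\wedge(\delta_0/\sqrt{\log n})$.

**Proposition 5.3.** Let $h\ge1$, $M\ge M_0(h)$, $n\ge3$ and $p\le n$. There are a number
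$$\theta\ge c\Big[\delta_*^h+\Big\{\frac{\sigma_*^2}{\log(e+\sigma_*/\delta_*)}\Big\}^{h/2}\Big]$$
and two priors on $\mathcal P$, supported on $\{\beta_1=0\}$ and $\{\beta_1=\theta\}$, whose $n$-sample mixtures are within total variation distance $1/4$.

The proposition gives $\mathfrak R(n,p)\ge\theta/2$. A more accurate estimator would yield a test with both error probabilities at most $1/4$, and hence total variation at least $1/2$. Under the hypothesis of Theorem 2.5(a), $\sigma_*=r$. In general, $\sigma_*\ge r/\sqrt{\log n}$. Both lower bounds follow.

*Proof.* It suffices to obtain each term in $\theta$ separately. We begin with the second, assuming that $d=p-1$ exceeds a large absolute constant. For smaller $d$, the first term dominates.

*Step 1: laws with a Gaussian posterior.* Write $Z=(\xi,W)$, with $\xi\in\{-1,1\}$ and $W\in\mathbb R^d$. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to one on $[-1,1]$ and zero outside $[-2,2]$. Put $\chi_0(x)=\chi(x/\delta_0)$ and $c_0=\frac12\wedge(4\|\chi'\|_\infty)^{-1}$. For a small constant $c>0$, fixed at the end, set
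$$\sigma=c\sigma_*,\qquad J=9\log(e+n\sigma^{2h+1}),\qquad \tau=c(\sigma/\sqrt J)^h,$$
$$\psi(x)=\cos(\sqrt J\,x/\sigma)\,e^{-x^2/(2\sigma^2)}.$$

For $v\in\mathbb R^d$, define a law $\mathbb P_{v,0}$ as follows. The label $Y$ is a uniform sign,
$$V\mid Y\sim N(Y,1),\qquad W\mid V,Y\sim N(Y\chi_0(V)v,\,I_d),$$
and $\xi$ is an independent uniform sign. Let $\mathbb P_{v,\tau}$ have density
$$1+\tau\xi Y\psi(V+v^\top W)$$
with respect to $\mathbb P_{v,0}$. The law of $(V,W,Y)$ is the same under both. Give $v$ the prior $N(0,\sigma^2I_d/d)$.

For every $v$, the variable $V+v^\top W$ has density bounded by an absolute constant. Indeed, it equals $V+Y\chi_0(V)\|v\|^2$ plus independent $N(0,\|v\|^2)$ noise. If $\|v\|\le c_0\delta_0$, the map $x\mapsto x\pm\chi_0(x)\|v\|^2$ has derivative at least $3/4$. Otherwise, the region $|V|>2\delta_0$ contributes at most one to the density, and its complement contributes at most $C\delta_0/\|v\|$. Consequently, with $e_i=\exp\{-(V_i+v^\top W_i)^2/(2\sigma^2)\}$,
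$$\mathbb E[e_i^2\mid v]\le C\sigma.\tag{5.15}$$

*Step 2: the mixtures are close.* Let $\mathbb E_0$ denote expectation under the mixture with $\tau=0$, and $\langle\cdot\rangle$ the corresponding posterior expectation. The posterior does not depend on the $\xi_i$. It is Gaussian, with precision matrix $\{d/\sigma^2+\sum_i\chi_0(V_i)^2\}I_d$.

Let $E$ be the event that $\sum_i\chi_0(V_i)^2\le d/\sigma^2$. Under either mixture, Markov's inequality gives
$$P(E^c)\le Cn\delta_0\sigma^2/d\le Cc^2.$$

Write $\psi_i=\psi(V_i+v^\top W_i)$. For $\mathcal S\subseteq\{1,\dots,n\}$, put $\psi_{\mathcal S}=\prod_{i\in\mathcal S}\psi_i$ and $e_{\mathcal S}=\prod_{i\in\mathcal S}e_i$. The likelihood ratio of the mixtures is $\mathcal L=\langle\prod_i(1+\tau\xi_iY_i\psi_i)\rangle$. Orthogonality of products of the $\xi_i$ gives
$$\mathbb E_0[1_E(\mathcal L-1)^2]=\sum_{\mathcal S\ne\emptyset}\tau^{2|\mathcal S|}\,\mathbb E_0\big[1_E\langle\psi_{\mathcal S}\rangle^2\big].\tag{5.16}$$
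By Jensen's inequality and (5.15),
$$\mathbb E_0\langle\psi_{\mathcal S}\rangle^2\le\mathbb E_0\langle e_{\mathcal S}\rangle^2\le(C\sigma)^{|\mathcal S|}.$$

We improve this bound for $|\mathcal S|\le d/16$. Let $W_{\mathcal S}$ have rows $W_i^\top$, $i\in\mathcal S$, and let
$$E_{\mathcal S}=\{W_{\mathcal S}W_{\mathcal S}^\top\succeq(d/4)I\}.$$
On $E\cap E_{\mathcal S}$, the posterior law of $(V_i+v^\top W_i)_{i\in\mathcal S}$ is Gaussian with covariance at least $\sigma^2I/8$. After reweighting by $e_{\mathcal S}$ and normalizing, it is Gaussian with covariance at least $\sigma^2I/9$. The product of the cosines is an average of complex exponentials whose frequency vectors have squared length $J|\mathcal S|/\sigma^2$. Therefore
$$|\langle\psi_{\mathcal S}\rangle|\le e^{-J|\mathcal S|/18}\langle e_{\mathcal S}\rangle\qquad\text{on }E\cap E_{\mathcal S}.$$

Given $v$, the components of the $W_i$ orthogonal to $v$ are standard Gaussian and independent of the $e_i$. The least singular value of a $k\times k'$ standard Gaussian matrix, $k\le k'$, is below $\sqrt{k'}-\sqrt k-t$ with probability at most $e^{-t^2/2}$ (Davidson and Szarek, 2001). Applying this to those components gives
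$$\mathbb E_0\big[1_{E_{\mathcal S}^c}\langle\psi_{\mathcal S}\rangle^2\big]\le\mathbb E_0\big[1_{E_{\mathcal S}^c}e_{\mathcal S}^2\big]\le e^{-d/50}(C\sigma)^{|\mathcal S|}.$$

Put $y=Cn\sigma\tau^2$. Using $\binom nk\le n^k/k!$, we bound (5.16) by
$$\big\{\exp(ye^{-J/9})-1\big\}+e^{y-d/50}+\sum_{k>d/16}\frac{y^k}{k!}.$$
The last sum is at most $e^{ey-d/16}$. Our choices give
$$ye^{-J/9}\le Cc^2,\qquad y\le Cc^2n\delta_0\sigma^2\le Cc^4d.$$
For $c$ small and $d$ large, the two mixtures are therefore within total variation distance $1/8$.

*Step 3: passing to the model class.* Restrict the prior to $\|v\|\le2\sigma$, and condition each law on the slab
$$|T|\le c_0\delta_0,\qquad T=v^\top W.$$
The restriction removes prior mass $O(1/d)$. Since $\sigma\sqrt{\log n}\le c\delta_0$, the probability that any of the $n$ observations falls outside the slab is at most $2n\exp\{-c_0^2\log n/(32c^2)\}$. The new mixtures are thus within distance $1/4$.

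We check membership in $\mathcal P$ for the perturbed laws; the case $\tau=0$ is the same. Let $\nu$ be the law of an independent uniform sign and a standard Gaussian vector, and let $\phi$ be the standard normal density. On the slab, the density of $(V,Y,Z)$ at $V=x$, with respect to Lebesgue measure, counting measure and $\nu$, is proportional to
$$\phi(x-Y)\exp\{Y\chi_0(x)T-\chi_0(x)^2\|v\|^2/2\}\,\{1+\tau\xi Y\psi(x+T)\}.\tag{5.17}$$
Hence $\mathbb E[Y\mid V=x,Z]=\tanh\mu(x)$, where
$$\mu(x)=x+\chi_0(x)T+\operatorname{artanh}\{\tau\xi\psi(x+T)\}.$$
Since $|\chi_0'T|\le1/4$ and $\tau\|\psi'\|_\infty\le Cc$, we have $\mu'\in[1/2,3/2]$.

Let $\theta$ solve $\theta=\operatorname{artanh}\{\tau\psi(\theta)\}$. The same derivative bound shows that the solution is unique and lies in $[2\tau/3,4\tau]$. The point $x=-T-\theta\xi$ lies where $\chi_0=1$, and $\mu$ vanishes there because $\psi$ is even. Thus, with $\beta=(\theta,v)$,
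$$\mu(V)/R\in[1/2,3/2].$$
Any conditional probability $\pi\in(0,1)$ for which $\pi-1/2$ has the sign of $R$ arises from (1.1). Take $\epsilon$ conditionally centered normal with standard deviation $R/\Phi^{-1}(\pi)$.

By (5.17), the density of $Z$ with respect to $\nu$ is bounded above and below on the slab. There $|Z^\top\beta|\le1$ and $f$ is bounded. Both $f(t\mid Z)$ and $g(t,Z)/t$ are bounded below for $0<|t|\le8$.

The complement of the slab has $\nu$-probability at most $1/16$. So does $\{|u^\top Z|>8\}$ when $\|u\|\le2$. Since $\mathbb E_\nu(u^\top Z)^4\le3\|u\|^4$, the Cauchy–Schwarz inequality gives
$$\mathbb E_\nu\big[(u^\top Z)^2\,1\{|u^\top Z|\le8,\ |T|\le c_0\delta_0\}\big]\ge(1-\sqrt{3/8})\,\|u\|^2.$$
Assumptions 2.1 and 2.3 follow.

As functions of $x$, the three factors in (5.17) have Hölder norms at most
$$C,\qquad C\{1+(|T|+\sigma^2)\delta_0^{-h}\},\qquad C\{1+\tau(\sqrt J/\sigma)^h\}\le C.$$
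The function $g(\cdot,Z)$ is a translate of the difference of (5.17) at $Y=\pm1$, divided by a normalizer bounded below. Since $\sigma\le\delta_0^h$, Assumption 2.2 holds with $L(Z)=C(1+|T|/\sigma)$. This proves the second term in $\theta$.

*Step 4: the fixed-dimensional term.* For any $p\ge1$, use the same laws with $v=0$, $\psi(x)=e^{-x^2/(2\delta_*^2)}$ and $\tau=c\delta_*^h$. The verification in Step 3 applies, with $\chi_0$ playing no role. The chi-square divergence per observation is at most $C\tau^2\delta_*=Cc^2/n$. For small $c$, the product laws are within total variation distance $1/4$. ∎

**Remark.** If $L$ is required to be constant, take $\sigma=cr/\sqrt{\log n}$ and use the slab $|T|\le c_0r$. The same proof gives the lower bound in Theorem 2.5(b).

### 5.6. Proof of Theorem 2.7

Suppose a law has $\|\beta\|\le1$ and the following properties:

1. The variable $R$ has bounded density, and $\mathbb E[Y\mid X]$ has the sign of $R$ and modulus at least $c(|R|\wedge1)$.
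2. On a set of $\nu$-probability at least $15/16$, we have $|Z^\top\beta|\le1$, the law of $Z$ dominates $c\nu$, and the conditional density of $V$ is at least $c$ on $[-2,2]$.

Then both conditions of MBR hold for $\beta^0=(1,\beta)/\|(1,\beta)\|$. The transition condition follows directly from property 1.

For the wedge condition, write $b^0=(b_0,b')$. If $b_0\le0$, the two classifiers disagree on a half-line of values of $V$ with endpoint $-Z^\top\beta$. This has probability at least a constant. If $b_0>0$, they disagree on an interval with that endpoint and length $|u^\top Z|$, where $u=b'/b_0-\beta$. The Paley–Zygmund inequality gives $\nu(|u^\top Z|\ge\|u\|/2)\ge3/16$. The disagreement probability is therefore at least $c(\|u\|\wedge1)$, and $\|b^0-\beta^0\|\le2(\|u\|\wedge1)$.

**Part (a).** The laws in Proposition 5.3 with $h=1$ have properties 1 and 2. The coordinate of $\beta^0$ belonging to $\xi$ is zero under one prior and at least $\theta/2\ge c(p/n)^{1/3}/\log n$ under the other.

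**Part (b).** As in Cai and Guo (2017), we hide the coefficient of interest behind an interaction with an undetectable sparse direction. Let $V$ be uniform on $[-2,2]$ and independent of $Z=(\xi,W)\sim\nu$. Under the null, $\mathbb E[Y\mid X]=V/24$. For a small $c>0$, put
$$H=(s\log p/n)^{1/3},\qquad \sigma=cH,\qquad \theta=c\sigma.$$

Draw $v$ uniformly among the vectors with $s-2$ nonzero entries, each equal to $(s-2)^{-1/2}$. Then $T=v^\top W$ is standard normal. Define the odd, bounded function
$$k(t)=\begin{cases}1/t,&|t|\ge1,\\ t/\mathbb E[T^2\mid|T|<1],&|t|<1.\end{cases}$$
Let $R=V+\sigma T+\theta\xi$. Under the alternative, set $\mathbb E[Y\mid X]=(V+D_v)/24$, where
$$D_v=\begin{cases}1\{|V|\le H(1\vee|T|)\}\,\big[R\{1-c\xi k(T)\}-V\big],&|\sigma T|\le3,\\ 3\operatorname{sgn}T,&|\sigma T|>3.\end{cases}$$
In the first case $(V+D_v)/R\in[1/2,2]$. In the second, $V+D_v$ has the sign of $R$ and modulus at least one. Always $|V+D_v|\le12$. So the law has properties 1 and 2, and its normalized parameter is $s$-sparse.

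The bracket in the definition of $D_v$ equals
$$\sigma T-c(\xi V+\theta)k(T)+\theta\xi\{1-Tk(T)\}.$$
The first two terms are odd in $T$. The last vanishes for $|T|\ge1$ and has mean zero on $|T|<1$, where the indicator does not depend on $T$. Hence $\mathbb E[D_v\mid V,\xi]=0$. Also,
$$|D_v|\le CcH(1\vee|T|)\,1\{|V|\le H(1\vee|T|)\},$$
so $\mathbb ED_v^2\le Cc^2H^3$.

For an independent copy $v'$, expansion in Hermite polynomials gives
$$0\le\mathbb E[D_vD_{v'}\mid V,\xi]\le\langle v,v'\rangle\,\mathbb E[D_v^2\mid V,\xi].$$
Let $O$ be the size of the overlap of the two supports. The chi-square divergence of the alternative mixture from the null is at most
$$\mathbb E\exp\{Cc^2nH^3\langle v,v'\rangle\}-1\le\mathbb E\,p^{3Cc^2O}-1\le\exp\Big\{\frac{s^2(p^{3Cc^2}-1)}{p-1}\Big\}-1.$$
The last step bounds the hypergeometric moment generating function by the binomial one (Hoeffding, 1963). Since $s^2\le p^{1-2\gamma}$, the right side is at most $1/4$ for $c=c(\gamma)$ small enough.

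The total variation distance is therefore at most $1/4$. The coordinate of $\beta^0$ belonging to $\xi$ is zero under the null and at least $\theta/2=c^2H/2$ under the alternative. ∎
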